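\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\def\la{\lambda}
\def\si{\sigma}
\def\de{\delta}
\def\ve{\varepsilon}
\def\EE{\mathbb E}
\def\CC{\mathbb C}
\def\ED{\mathcal E}

\title{Permanental dominance for almost all immanants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lieb conjectured in 1966 that the permanent of a positive semidefinite matrix is at least as large as each of its normalized immanants. We prove this for all partitions of $n$ with at most $cn$ rows and at most $cn$ columns, where $c>0$ is a universal constant, and thus for almost all partitions. For the remaining partitions we prove the inequality up to a factor $n^{O(\log n)}$. The proof combines Naruse's hook-length formula with a new bound on sums over conjugacy classes.
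\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The classical \emph{Schur inequality} states that, on positive semidefinite matrices, the determinant is the smallest of the normalized immanants~\cite{Sch}. The \emph{permanental dominance conjecture} of Lieb~\cite{Lieb} predicts that the permanent is the largest. Lieb stated it for characters of all permutation groups. We consider the most studied case, that of the full symmetric group.

Formally, let $\la$ be a partition of $n$, let $\chi^\la$ be the corresponding irreducible character of $S_n$, and let $f^\la=\chi^\la(1)$. For an $n\times n$ matrix $A=(a_{ij})$, write
$$
a_\si\,:=\,\prod_{i=1}^n a_{i,\si(i)}\,,\qquad
d_\la(A)\,:=\,\frac{1}{f^\la}\sum_{\si\in S_n}\chi^\la(\si)\,a_\si\,,\qquad
\Pi(A)\,:=\,\prod_{i=1}^n a_{ii}\,.
$$
Thus $d_{(n)}=\per$ and $d_{(1^n)}=\det$. The conjecture says that
\begin{equation}\label{eq:PDC}\tag{PDC}
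d_\la(A)\,\le\,\per A\qquad\text{for all Hermitian positive semidefinite } A.
\end{equation}

This is known for partitions with at most two parts larger than~$1$, by James and Liebeck~\cite{JL}, and Heyfron~\cite{Hey} ordered all hook immanants. In a long series of papers, Pate added further families and settled all $n\le 13$, see~\cite{P1,P2} and the survey~\cite{Wan}. The infinite families known to us have either a bounded number of parts larger than~$2$, or a very long first row. They contain neither large squares nor large staircases. One natural approach, through the stronger \emph{permanent-on-top conjecture}, was closed by a counterexample of Shchesnovich~\cite{Shc}.

In this paper we prove \eqref{eq:PDC} for all shapes without long rows and columns. Denote $s(\la):=\max\{\la_1,\la_1'\}$.

\begin{theorem}\label{t:main}
There are universal constants $c,C>0$ with $cC\le 1$, such that the following holds. For every $\la\vdash n$ with $s(\la)\le cn$, and every positive semidefinite $n\times n$ matrix $A$, we have:
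$$
\bigl|\,d_\la(A)-\Pi(A)\,\bigr|\;\le\; C\,\frac{s(\la)}{n}\,\bigl(\per A-\Pi(A)\bigr).
$$
In particular, $d_\la(A)\le \per A$.
\end{theorem}

The factor $s(\la)/n$ is optimal up to a constant (Example~\ref{e:sharp}). Note that there is no restriction on the rank, the norm or the entries of~$A$.

\begin{corollary}\label{c:almost}
The proportion of partitions $\la\vdash n$ for which \eqref{eq:PDC} holds is $1-e^{-\Omega(\sqrt n)}$.
\end{corollary}

We do not prove the conjecture in full. For shapes with a long row or column, we obtain only the following weaker inequality.

\begin{theorem}\label{t:all}
There is a universal constant $C'$, such that for all $n\ge2$, all $\la\vdash n$ and all positive semidefinite $n\times n$ matrices $A$, we have:
$$
d_\la(A)\,\le\, n^{C'\log n}\,\per A\,.
$$
\end{theorem}

The proof of Theorem~\ref{t:main} has two independent parts. The first shows that $\chi^\la(\si)/f^\la$ is exponentially small in the number of points moved by~$\si$. Here we follow the idea of Morales, Pak and Panova~\cite{MPP2}, who estimate the number $f^{\la/\mu}$ of standard Young tableaux of skew shape by bounding the terms in Naruse's positive formula. This idea was first applied to characters in~\cite{OTT,T1}.

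The second part is the main new ingredient. For a partition $\rho$ with all parts at least~$2$, let $\Sigma_\rho(A)$ be the sum of $a_\si$ over all $\si\in S_n$ whose nontrivial cycles have lengths $\rho_1,\rho_2,\ldots$ We show in Theorem~\ref{t:class} that for $\rho\neq\varnothing$,
$$
(\ast)\qquad\quad \bigl|\Sigma_\rho(A)\bigr|\;\le\; 2\cdot 1000^{|\rho|}\,\bigl(\per A-\Pi(A)\bigr).
$$
The point of $(\ast)$ is that the constant depends on the number $|\rho|$ of moved points, but not on~$n$.

\smallskip

We begin with the known inequalities for permanents and a motivating example (Section~\ref{s:per}). The character bound is proved in Section~\ref{s:hooks}. In Section~\ref{s:structure} we describe matrices with a given permanent, and in Section~\ref{s:class} we use this description to prove~$(\ast)$. The results stated above are derived in Section~\ref{s:proofs}. Final remarks are collected in Section~\ref{s:fin}.

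\section{Permanents of positive semidefinite matrices}\label{s:per}

\subsection{Notation}
We refer to~\cite{EC2} for partitions, tableaux and symmetric functions. All logarithms are natural, and $[n]=\{1,\ldots,n\}$. The \emph{support} $\supp\si$ of a permutation is the set of points it moves.

All positive semidefinite matrices are complex Hermitian, and $A\preceq A'$ means that $A'-A$ is positive semidefinite. We write $\|A\|$ for the operator norm and $\|A\|_F$ for the Frobenius norm. For $S\subseteq[n]$, denote by $A_S$ the principal submatrix, with $\per A_\varnothing=1$.

A \emph{correlation matrix} is a positive semidefinite matrix with all diagonal entries equal to~$1$. It suffices to prove Theorem~\ref{t:main} and $(\ast)$ for such matrices. Indeed, if some $a_{ii}=0$, then row $i$ is zero and all $a_\si$ vanish. Otherwise, replacing $a_{ij}$ by $a_{ij}/\sqrt{a_{ii}a_{jj}}$ divides every $a_\si$ by $\Pi(A)$.

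\subsection{Known inequalities}
We use the following three results.

\begin{theorem}[Schur \cite{Sch}]\label{t:schur}
For positive semidefinite $A$, we have $d_\la(A)\ge\det A\ge 0$ for all~$\la$.
\end{theorem}

\begin{theorem}[Lieb \cite{Lieb}]\label{t:lieb}
For positive semidefinite $A$ and all $S\subseteq[n]$, we have
$$\per A\,\ge\,\per A_S\cdot\per A_{[n]\setminus S}\,.$$
\end{theorem}

In particular, $\per A\ge\Pi(A)$, and for correlation matrices $1\le\per A_S\le\per A$.

\begin{theorem}[Anari, Gurvits, Oveis Gharan and Saberi \cite{AGOS}]\label{t:agos}
For every $n\times n$ correlation matrix $A$, there is a diagonal matrix $\Gamma\succeq A$ with $\det\Gamma\le 5^n\per A$.
\end{theorem}

The constant in~\cite{AGOS} is $e^{1+\gamma}\approx 4.84$, where $\gamma$ is Euler's constant.

We also need the Gaussian form of the permanent. Write $a_{ij}=\langle v_i,v_j\rangle$ with $v_i\in\CC^n$. Let $w\in\CC^n$ have density $\pi^{-n}e^{-|w|^2}$, and let $g_j=\langle w,v_j\rangle$. The complex Wick formula~\cite{Reed} gives:
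\begin{equation}\label{eq:wick}
\per A_S\,=\,\EE\prod_{j\in S}|g_j|^2\qquad\text{for all } S\subseteq[n].
\end{equation}

\subsection{Square shape}\label{ss:square}
Let us see what these inequalities give directly. The regular character and the permutation character of the Young subgroup $S_{\la_1}\times S_{\la_2}\times\cdots$ contain $\chi^\la$ with multiplicities $f^\la$ and~$1$. Theorems~\ref{t:schur} and~\ref{t:lieb} then imply
$$
d_\la(A)\,\le\,\frac{n!}{(f^\la)^2}\,\per A\qquad\text{and}\qquad
d_\la(A)\,\le\,\frac{n!}{f^\la\,\la_1!\,\la_2!\cdots}\,\per A\,.
$$
Take $\la=(k^k)$ and $n=k^2$. The hook-length formula gives
$$\log f^\la\,=\,\tfrac12\, n\log n+\bigl(\tfrac12-2\log 2\bigr)n+o(n),$$
so the two factors are $e^{(4\log2-2)n+o(n)}$ and $e^{(2\log 2-1/2)n+o(n)}$. Both are exponentially large, while Theorem~\ref{t:main} gives the factor~$1$ for all large~$k$.

\section{Hook formula and characters}\label{s:hooks}

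\subsection{Excited diagrams}
Let $\mu\subseteq\la$. Start with the squares of $\mu$, viewed as a subset $D$ of~$\la$. An \emph{excited move} replaces $(i,j)\in D$ by $(i+1,j+1)$. It is allowed when all of $(i+1,j)$, $(i,j+1)$, $(i+1,j+1)$ lie in $\la\setminus D$. The sets obtained by such moves are the \emph{excited diagrams}, and $\ED(\la/\mu)$ denotes the set of them. Let $h(u)$ be the hook-length of $u$ in~$\la$.

\begin{theorem}[Naruse \cite{Nar}, see also \cite{MPP1}]
For all $\mu\subseteq\la$, we have:
\begin{equation}\label{eq:NHLF}\tag{NHLF}
f^{\la/\mu}\,=\,|\la/\mu|!\sum_{D\in\ED(\la/\mu)}\ \prod_{u\in\la\setminus D}\frac1{h(u)}\,.
\end{equation}
\end{theorem}

\subsection{Bound for skew shapes}
The upper bound in~\cite{MPP2} replaces each term of \eqref{eq:NHLF} by the largest one. We replace each hook by a diagonal hook instead, and then sum over the excited diagrams. A bound of the following form is due to Teyssier~\cite{T1}; we include a short proof.

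\begin{lemma}\label{l:skew}
Let $\la\vdash n$, $\mu\vdash k\ge1$ and $\mu\subseteq\la$. Then
$$
\frac{f^{\la/\mu}}{f^\la}\,\le\, e^{3k}\left(\frac{2s(\la)}{n}+\frac1{\sqrt k}\right)^{k}.
$$
\end{lemma}

\begin{proof}
Put $\theta=2s(\la)/n$, and $x_t=h(t,t)/n$ for $(t,t)\in\la$. Then $\sum_t x_t=1$ and $x_t\le\theta$. Since hook-lengths decrease along rows and columns, we have $h(i,j)\le n\,x_{\min(i,j)}$. Divide \eqref{eq:NHLF} by the usual hook-length formula, and use $n!/(n-k)!\ge (n/e)^k$. We obtain:
\begin{equation}\label{eq:skew1}
\frac{f^{\la/\mu}}{f^\la}\,=\,\frac{(n-k)!}{n!}\sum_{D\in\ED(\la/\mu)}\prod_{u\in D}h(u)\,\le\,
e^k\sum_{D\in\ED(\la/\mu)}\ \prod_{(i,j)\in D}x_{\min(i,j)}\,.
\end{equation}

Cut $\mu$ into \emph{arms} $\{(i,j)\in\mu: j\ge i\}$ with $i$ fixed, and \emph{legs} $\{(i,j)\in\mu: i>j\}$ with $j$ fixed. Let $m_1,\ldots,m_r$ be the sizes of the nonempty pieces. Then $\sum m_i=k$ and $r\le2\sqrt k$.

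Given $D$, label each square of $\mu$ by the smaller coordinate of its position in~$D$. The labels determine~$D$. A square never makes more moves than its right or lower neighbor, so the labels increase weakly along every arm and every leg. Therefore, the last sum in~\eqref{eq:skew1} is at most $\prod_i \mathbf h_{m_i}(x)$, where $\mathbf h_m$ is the complete symmetric polynomial.

We have $\sum_t x_t^{\,j}\le\theta^{j-1}$ for all $j\ge1$. Expanding $\mathbf h_m$ in power sums gives
$$
\mathbf h_m(x)\,\le\,\frac1{m!}\prod_{j=0}^{m-1}(1+j\theta)\,\le\, e^m\left(\theta+\frac1m\right)^m
\le\, e^m\left(\theta+\frac1{\sqrt k}\right)^m\max\left\{1,\frac{\sqrt k}{m}\right\}^m.
$$
The last factor is at most $e^{\sqrt k/e}$, so the product of these factors over all pieces is at most $e^{2k/e}\le e^k$. This implies the result.
\end{proof}

\subsection{Bound for characters}
Let $|\si|$ denote the least number of transpositions with product~$\si$. Note that $\frac12|\supp\si|\le|\si|\le|\supp\si|$.

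\begin{theorem}[F\'eray and \'Sniady \cite{FS}]\label{t:FS}
There is a constant $\alpha>0$, such that for all $\la\vdash n$ and $\si\in S_n$, we have
$$|\chi^\la(\si)|/f^\la\,\le\,\bigl(\alpha\max\{s(\la),|\si|\}/n\bigr)^{|\si|}.$$
\end{theorem}

\begin{theorem}[Larsen and Shalev \cite{LS}]\label{t:LS}
There is a constant $k_0$, such that for all $k\ge k_0$, all $\mu\vdash k$ and all $\tau\in S_k$ without fixed points, we have $|\chi^\mu(\tau)|\le (f^\mu)^{2/3}$.
\end{theorem}

In fact, \cite{LS} gives the exponent $\frac12+o(1)$. Theorem~\ref{t:FS} is too weak for us when $|\si|$ is of order~$n$, and this is where the hook formula is needed.

\begin{proposition}\label{p:char}
Let $\la\vdash n$, $s=s(\la)$ and $\ve=s/n$. Suppose $\ve\le\min\{1/\alpha,1/k_0\}$. For $\si\in S_n$ with $|\supp\si|=k$, we have:
$$
\frac{|\chi^\la(\si)|}{f^\la}\,\le\,
\begin{cases}
(\alpha\ve)^{k/2}&\text{if } k\le s,\\
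(8\,\ve^{1/6})^{k}&\text{if } k>s.
\end{cases}
$$
\end{proposition}

\begin{proof}
The first case follows from Theorem~\ref{t:FS}. For the second, note that $s^2\ge n$, so $k>s\ge1/\ve\ge k_0$. Lemma~\ref{l:skew} then gives
$$f^{\la/\mu}/f^\la\,\le\,(3e^3\sqrt\ve\,)^k\,\le\,(64\sqrt\ve\,)^k\qquad\text{for all }\mu\vdash k.$$
Let $\tau$ be the restriction of $\si$ to its support. By the branching rule,
$$\chi^\la(\si)=\sum_{\mu\vdash k}f^{\la/\mu}\chi^\mu(\tau)\qquad\text{and}\qquad f^\la=\sum_{\mu\vdash k}f^{\la/\mu}f^\mu.$$
There are at most $2^k$ partitions of~$k$. By Theorem~\ref{t:LS}, we conclude:
$$
\frac{|\chi^\la(\si)|}{f^\la}\,\le\,\sum_{\mu\vdash k}\left(\frac{f^{\la/\mu}f^\mu}{f^\la}\right)^{2/3}\left(\frac{f^{\la/\mu}}{f^\la}\right)^{1/3}\le\,2^k\,(64\sqrt\ve\,)^{k/3},
$$
as desired.
\end{proof}

\begin{remark}
The combination of the branching rule, \eqref{eq:NHLF} and Theorem~\ref{t:LS} is due to Olesker-Taylor, Teyssier and Th\'evenin~\cite{OTT}. Sharper character bounds are proved in~\cite{T1,T2}. We claim no novelty for Proposition~\ref{p:char}.
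\end{remark}

\section{Matrices with a given permanent}\label{s:structure}

The next lemma shows that a correlation matrix becomes well behaved after deleting $O(\log\per A)$ rows and columns. The constants do not depend on~$n$.

\begin{lemma}\label{l:structure}
Let $A$ be an $n\times n$ correlation matrix, and let $\Phi=\log\per A$. There is a partition $[n]=H\sqcup L$, such that
$$
|H|\,\le\,12\,\Phi,\qquad \|A_L\|\,\le\,12,\qquad \|A_L-I\|_F^2\,\le\,440\,\Phi\,.
$$
\end{lemma}

We prove the lemma in three steps.

\subsection{Choice of the partition}
In the notation of~\eqref{eq:wick}, for $0<z<1$ define
$$
y_j\,=\,1-z+z|g_j|^2,\qquad Q(z)\,=\,\EE\prod_{k}y_k\,,\qquad Q_j(z)\,=\,\EE\prod_{k\ne j}y_k\,.
$$
By~\eqref{eq:wick}, we have $Q(z)=\sum_S z^{|S|}(1-z)^{n-|S|}\per A_S$. Thus $1\le Q(z)\le\per A$.

Let $\eta_j=1-Q_j/Q$. Since $z\,\partial y_j/\partial z=y_j-1$, we have $zQ'/Q=\sum_j\eta_j$. Integrate this against $dz/z$ over $[\frac18,\frac14]$. The integral is at most~$\Phi$, so for some $z$ in this interval,
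\begin{equation}\label{eq:eta}
\sum_{j}\eta_j\,\le\,\frac{\Phi}{\log 2}\,\le\,\frac32\,\Phi\,.
\end{equation}
Fix this $z$, and set
$$H=\{j:\eta_j>1/8\},\qquad L=[n]\setminus H.$$
We will see in~\eqref{eq:eta2} that all $\eta_j\ge0$. Hence $|H|\le 12\,\Phi$.

Let $\EE_\nu$ denote the expectation under the probability measure with density $Q^{-1}\prod_k y_k$ relative to the Gaussian measure. Then $\EE_\nu[y_j^{-1}]=1-\eta_j$, which is at least $7/8$ for $j\in L$.

\subsection{Operator norm}
For $u\in\CC^n$ and a smooth function $F$ on $\CC^n$, let
$$\Delta_uF(w)\,=\,\partial_t\,\partial_{\bar t}\,F(w+tu)\big|_{t=0}\,,\qquad t\in\CC.$$
For $F>0$, we have
\begin{equation}\label{eq:lap}
\Delta_uF\,=\,F\,\bigl(\Delta_u\log F+|\partial_t\log F|^2\bigr)\,\ge\, F\,\Delta_u\log F.
\end{equation}
A direct calculation gives:
\begin{equation}\label{eq:lap2}
\Delta_u\log y_k\,=\,\frac{z(1-z)\,|\langle u,v_k\rangle|^2}{y_k^2}\,,\qquad \Delta_u|w|^2\,=\,|u|^2.
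\end{equation}
Apply~\eqref{eq:lap} to $F=e^{-|w|^2}\prod_k y_k$ and integrate over $\CC^n$. The integral of $\Delta_uF$ is zero, so
$$
z(1-z)\sum_k|\langle u,v_k\rangle|^2\;\EE_\nu[y_k^{-2}]\,\le\,|u|^2.
$$
Here $z(1-z)\ge7/64$. For $k\in L$, Jensen's inequality gives $\EE_\nu[y_k^{-2}]\ge(7/8)^2$. Therefore $\sum_{k\in L}|\langle u,v_k\rangle|^2\le12\,|u|^2$ for all~$u$, which means that $\|A_L\|\le12$.

\subsection{Frobenius norm}
Fix $j$, and now let $F=\prod_{k\ne j}y_k$ and $u=v_j$. Since $|v_j|=1$, we have $\Delta_u\,e^{-|w|^2}=(|g_j|^2-1)\,e^{-|w|^2}$. Integration by parts gives
$$
Q-Q_j\,=\,z\,\EE\bigl[(|g_j|^2-1)F\bigr]\,=\,z\,\EE\bigl[\Delta_uF\bigr].
$$
Use~\eqref{eq:lap} and~\eqref{eq:lap2}, and divide by~$Q$:
\begin{equation}\label{eq:eta2}
\eta_j\,\ge\, z^2(1-z)\sum_{k\ne j}|a_{jk}|^2\;\EE_\nu\bigl[y_j^{-1}y_k^{-2}\bigr]\,\ge\,0.
\end{equation}

Let $j,k\in L$ be distinct. Since $z\le 1/4$, we have $\bigl(\frac43-y_j^{-1}\bigr)\bigl(\frac43-y_k^{-1}\bigr)\ge0$. Taking expectations,
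$$
\EE_\nu\bigl[y_j^{-1}y_k^{-1}\bigr]\,\ge\,\frac43\cdot\frac74-\frac{16}9\,>\,\frac12\,.
$$
By the Cauchy--Schwarz inequality and $\EE_\nu[y_j^{-1}]\le1$, we get $\EE_\nu[y_j^{-1}y_k^{-2}]\ge1/4$. Also $z^2(1-z)\ge7/512$. Summing~\eqref{eq:eta2} over $j\in L$ and using~\eqref{eq:eta}, we conclude:
$$
\|A_L-I\|_F^2\,\le\,\frac{2048}{7}\cdot\frac32\,\Phi\,\le\,440\,\Phi\,.
$$
This completes the proof of Lemma~\ref{l:structure}.\qed

\section{Sums over conjugacy classes}\label{s:class}

\subsection{Cycle weights}
Let $p=(p_2,\ldots,p_n)\in\CC^{n-1}$. Denote by $p_\si$ the product of $p_{|\gamma|}$ over the cycles $\gamma$ of $\si$ of length $|\gamma|\ge2$, and define
$$
G_A(p)\,:=\,\sum_{\si\in S_n}p_\si\,a_\si\,.
$$
Throughout this section, $\de=10^{-3}$.

\begin{theorem}\label{t:disc}
Let $A$ be a correlation matrix, and suppose $|p_k|\le\de^k$ for all~$k$. Then $|G_A(p)|\le\per A$.
\end{theorem}

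Absolute values cannot be taken term by term here, since the $a_\si$ have arbitrary phases. We keep the cancellations by using traces, as in the MacMahon master theorem and its extension in~\cite{VJ}.

\begin{lemma}\label{l:piece}
Let $A$ and $p$ be as in Theorem~\ref{t:disc}. Let $S,L\subseteq[n]$ be disjoint, and suppose $\|A_L\|\le12$. Denote by $G_S$ the sum of $p_\si a_\si$ over all $\si$ with $S\subseteq\supp\si\subseteq S\cup L$. Then
$$
|G_S|\,\le\,30^{-|S|}\,\per A_S\cdot\exp\bigl(4\de^2\|A_L-I\|_F^2\bigr).
$$
\end{lemma}

\begin{proof}
Let $B=A_{S\cup L}-I$ and $X=\diag(x_i:i\in S\cup L)$. Consider the entire function
$$
Z(x)\,=\,\exp\left(\sum_{k=2}^n\frac{p_k}{k}\,\tr\bigl[(XB)^k\bigr]\right).
$$
The squarefree terms in $\frac1k\tr[(XB)^k]$ correspond to cycles of length~$k$. Thus, for $T\subseteq S\cup L$, the coefficient of $\prod_{i\in T}x_i$ in $Z$ is the sum of $p_\si a_\si$ over all $\si$ with support~$T$.

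By Theorem~\ref{t:agos}, there is a diagonal matrix $\Gamma\succeq A_S$ with $\det\Gamma\le5^{|S|}\per A_S$. Let the $x_i$ be independent random variables, chosen as follows.
\begin{itemize}
\item For $i\in S$, let $x_i$ be uniform on the circle of radius $1/(4\de\,\Gamma_{ii})$.
\item For $i\in L$, let $x_i=2e^{\sqrt{-1}\,\phi}$, where $\phi$ has density $(1+\cos\phi)/2\pi$ on $[0,2\pi]$.
\end{itemize}
For $i\in L$, we have $\EE[x_i]=1$ and $\EE[x_i^{\,m}]=0$ for all $m\ge2$. Therefore,
\begin{equation}\label{eq:extract}
G_S\,=\,\EE\Bigl[Z(x)\prod_{i\in S}x_i^{-1}\Bigr],\qquad\text{and so}\qquad
|G_S|\,\le\,(20\,\de)^{|S|}\per A_S\cdot\max|Z(x)|,
\end{equation}
where the maximum is over the possible values of~$x$.

It remains to bound~$Z$. Let $R=\diag(|x_i|)$ and $N=\de\,R^{1/2}BR^{1/2}$. Put $E=\Gamma\oplus12I$, and note that $E\succeq I$. Changing the sign of the off-diagonal blocks of $A_{S\cup L}$ preserves positive semidefiniteness, so $A_{S\cup L}\preceq2(A_S\oplus A_L)\preceq2E$. Hence
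$$-E\,\preceq\,-I\,\preceq\, B\,\preceq\,2E,\qquad\text{and}\qquad \|E^{-1/2}BE^{-1/2}\|\,\le\,2.$$
All entries of the diagonal matrix $\de RE$ are at most $1/4$. This implies $\|N\|\le1/2$. In particular, every row and every column of $N$ has Euclidean norm at most $1/2$, and
$$
\|N\|_F^2\,\le\,4\de^2\|A_L-I\|_F^2+|S|/2\,.
$$
Write $X=UR$ with $U$ diagonal and unitary. For $k\ge2$, we have:
$$
\bigl|p_k\tr[(XB)^k]\bigr|\,\le\,\bigl|\tr[(UN)^k]\bigr|\,\le\,\|N\|^{k-2}\,\|N\|_F^2\,.
$$
Since $\sum_{k\ge2}2^{2-k}/k\le1$, we get $|Z(x)|\le\exp\|N\|_F^2$. Substitute this into~\eqref{eq:extract}, and note that $20\,\de\sqrt e<1/30$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:disc}]
Choose $K\subseteq[n]$ which maximizes $2^{-|K|}\per A_K$. Then
\begin{equation}\label{eq:K}
\per A_S\,\le\,2^{|S|-|K|}\per A_K\qquad\text{for all } S\subseteq[n].
\end{equation}
Let $\Phi=\log\per A_{[n]\setminus K}$. Lemma~\ref{l:structure} applied to $A_{[n]\setminus K}$ gives a partition $[n]=K\sqcup H\sqcup L$.

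Group the permutations $\si$ according to $S=\supp\si\cap(K\cup H)$. By Lemma~\ref{l:piece} and~\eqref{eq:K}, we have:
$$
\begin{aligned}
|G_A(p)|\,&\le\, e^{1760\,\de^2\Phi}\sum_{S\subseteq K\cup H}30^{-|S|}\per A_S\\
&\le\, e^{1760\,\de^2\Phi}\;2^{-|K|}\left(\frac{16}{15}\right)^{|K|+|H|}\per A_K
\;\le\; e^{1760\,\de^2\Phi+|H|/15}\,\per A_K\,.
\end{aligned}
$$
Since $|H|\le12\,\Phi$, the last exponent is at most $0.81\,\Phi\le\Phi$. Thus
$$|G_A(p)|\,\le\,\per A_K\cdot\per A_{[n]\setminus K}\,\le\,\per A$$
by Theorem~\ref{t:lieb}.
\end{proof}

\subsection{A single class}
We now extract coefficients. The argument is the standard proof of Carath\'eodory's inequality for functions with positive real part.

\begin{theorem}\label{t:class}
Let $A$ be positive semidefinite, and let $\rho\ne\varnothing$ be a partition with all parts at least~$2$. Then
$$
(\ast)\qquad\quad \bigl|\Sigma_\rho(A)\bigr|\;\le\; 2\cdot 1000^{|\rho|}\,\bigl(\per A-\Pi(A)\bigr).
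$$
\end{theorem}

\begin{proof}
We may assume that $A$ is a correlation matrix and $|\rho|\le n$. Put $p_k=\de^k\zeta_k$ with $|\zeta_k|=1$. Then
$$
G_A(p)\,=\,1+\sum_{\rho\ne\varnothing}\de^{|\rho|}\,\Sigma_\rho(A)\,\zeta_{\rho_1}\zeta_{\rho_2}\cdots
$$
By Theorem~\ref{t:disc}, the function $\per A-\operatorname{Re}G_A(p)$ on the torus is nonnegative. Its mean is $\per A-1$. Its Fourier coefficient at $\zeta_{\rho_1}\zeta_{\rho_2}\cdots$ is $-\frac12\de^{|\rho|}\Sigma_\rho(A)$. Every Fourier coefficient of a nonnegative function is bounded in absolute value by the mean, and $(\ast)$ follows.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:main}}
Let $s=s(\la)$ and $\ve=s/n$. Choose $c_0>0$ so small that every $\ve\le c_0$ satisfies
$$
\ve\le\min\{1/\alpha,\,1/k_0,\,1/6\},\qquad 2000\sqrt{\alpha\ve}\le\tfrac12\,,\qquad 16000\,\ve^{1/6}\le\tfrac12\,.
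$$
Assume $\ve\le c_0$. Then $s\ge1/\ve\ge6$. Writing $\chi^\la(\rho)$ for the character value on the class indexed by~$\rho$, we have
$$
d_\la(A)-\Pi(A)\,=\,\sum_{\rho\ne\varnothing}\frac{\chi^\la(\rho)}{f^\la}\;\Sigma_\rho(A).
$$
There are at most $2^k$ terms with $|\rho|=k$. By Proposition~\ref{p:char} and $(\ast)$, the absolute value of the sum is at most $\per A-\Pi(A)$ times
$$
2\sum_{k=2}^{s}\bigl(2000\sqrt{\alpha\ve}\,\bigr)^k+\,2\sum_{k>s}\bigl(16000\,\ve^{1/6}\bigr)^k
\;\le\;4\bigl(2000^2\,\alpha+16000^6\bigr)\,\ve\,.
$$
Take $C=4(2000^2\alpha+16000^6)$ and $c=\min\{c_0,1/C\}$.\qed

\begin{example}\label{e:sharp}
Let $A$ be the identity matrix with the entries $a_{12}=a_{21}$ changed to $t\in(0,1]$. Let $\la=(s^r)$ be a rectangle with $s\ge 2r$. The normalized character of a transposition is $(s-r)/(n-1)$, so
$$
d_\la(A)-1\,=\,\frac{s-r}{n-1}\;t^2\,\ge\,\frac{s(\la)}{2n}\,\bigl(\per A-1\bigr).
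$$
Thus the factor $s(\la)/n$ in Theorem~\ref{t:main} has the right order.
\end{example}

\subsection{Proof of Corollary~\ref{c:almost}}
Let $P(n)$ denote the number of partitions of~$n$. Removing the first row or the first column shows that at most $2n\,P(\lfloor(1-c)n\rfloor)$ partitions have $s(\la)>cn$. The Hardy--Ramanujan formula $\log P(n)\sim\pi\sqrt{2n/3}$ implies the result.\qed

\subsection{Proof of Theorem~\ref{t:all}}
Let $\kappa(\la)$ be the least constant such that $d_\la\le\kappa(\la)\per$ on positive semidefinite matrices, and let $\kappa(\varnothing)=1$. By Theorem~\ref{t:main}, we have $\kappa(\la)\le1$ if $s(\la)\le cn$.

Suppose $\la_1>cn$, and let $\nu=(\la_2,\la_3,\ldots)$. By Pieri's rule, $\chi^\la$ is a constituent of the character induced from $\chi^{(\la_1)}\otimes\chi^\nu$. The other constituents have nonnegative immanants by Theorem~\ref{t:schur}. The value of the induced character at $\si$ is a sum over $\si$-invariant subsets of size~$\la_1$. Together with Theorem~\ref{t:lieb}, this gives:
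$$
f^\la\,d_\la(A)\,\le\,\sum_{|S|=\la_1}\per A_S\cdot f^\nu\,d_\nu\bigl(A_{[n]\setminus S}\bigr)\,\le\,\binom{n}{\la_1}f^\nu\,\kappa(\nu)\per A\,.
$$
By the hook-length formula and $\la_j'\le n/j$, we have:
$$
\binom{n}{\la_1}\frac{f^\nu}{f^\la}\,=\,\prod_{j=1}^{\la_1}\left(1+\frac{\la_j'-1}{\la_1-j+1}\right)\,\le\,
\exp\sum_{j=1}^{\la_1}\frac{n}{j\,(\la_1-j+1)}\,\le\,(en)^{2/c}.
$$
Hence $\kappa(\la)\le(en)^{2/c}\kappa(\nu)$. If $\la_1'>cn$, the same argument applies to the first column, since $\det A_S\le\per A_S$.

Each such step multiplies the size of the partition by less than $1-c$. After at most $1+(\log n)/c$ steps, we reach either the empty partition or one covered by Theorem~\ref{t:main}. Therefore $\log\kappa(\la)=O(\log^2n)$.\qed

\section{Final remarks and open problems}\label{s:fin}

\subsection{}
Our account of the earlier work on \eqref{eq:PDC} follows the 2022 survey~\cite{Wan}. We do not know of a later result which covers the shapes in Theorem~\ref{t:main}. The constant $c$ is very small, and we made no attempt to optimize it. Since $s(\la)\ge\sqrt n$, the theorem applies only when $n\ge c^{-2}$ and says nothing about small cases.

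\subsection{}
When $\la$ has a row or a column of length comparable to~$n$, its normalized character need not be small, and Theorem~\ref{t:disc} does not apply. The natural next step is a version of that theorem in a complex neighborhood of a Thoma character of the infinite symmetric group. It would also be interesting to replace the factor in Theorem~\ref{t:all} by a constant.

\subsection{}
Grone and Pierce~\cite{GP} proved that $\per A-1\ge\frac2n\sum_{i<j}|a_{ij}|^2$ for correlation matrices. The case $\rho=(2)$ of $(\ast)$ gives the same inequality with $2/n$ replaced by $1/(2\cdot10^6)$. What is the best constant independent of~$n$?

\subsection{}
Taking $p_k=t^{k-1}$ in Theorem~\ref{t:disc} gives
$$
\Bigl|\sum_{\si\in S_n}t^{|\si|}\,a_\si\Bigr|\,\le\,\per A\qquad\text{for all complex } t \text{ with } |t|\le10^{-6}.
$$
Up to normalization, these sums are the generalized permanents of Vere-Jones~\cite{VJ}. We do not know the largest disc in which this inequality holds for all~$n$.

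\end{document}
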